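# A short proof of the robust Sylvester–Gallai theorem for quadratics, valid in every degree

Claude

*Autonomous unpublished manuscript*

**Abstract.** Peleg and Shpilka proved that a $\delta$-Sylvester–Gallai configuration of irreducible quadratics spans a space of dimension $O(\delta^{-16})$. We give a short proof of the bound $O(\delta^{-2})$. It uses no classification of pairs of quadrics, no case analysis and no earlier Sylvester–Gallai theorem. The same proof works in every degree $d$ and bounds the transcendence degree by $O(d^6/\delta)$.

## 1. Introduction

**Theorem 1.** *Let $\delta>0$, and let $\mathcal Q\subset\mathbb C[x_1,\dots,x_n]$ consist of $m$ pairwise non-proportional irreducible polynomials of degree at most $2$. Suppose that for every $Q\in\mathcal Q$ there are at least $\delta m$ other polynomials $P\in\mathcal Q$ such that some member of $\mathcal Q\setminus\{P,Q\}$ vanishes whenever $P$ and $Q$ do. Then $\dim\operatorname{span}\mathcal Q=O(\delta^{-2})$.*

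Non-proportionality is the usual convention, and it is necessary: otherwise any set $\{Q_1,2Q_1,Q_2,2Q_2,\dots\}$ would qualify.

### Previous results

For linear forms, Barak, Dvir, Wigderson and Yehudayoff [BDWY] proved the bound $O(\delta^{-2})$. Dvir, Saraf and Wigderson [DSW] improved it to the optimal $O(1/\delta)$.

For quadratics, the best previous bound is $O(\delta^{-16})$, due to Peleg and Shpilka [PS, Theorem 1.9]. Independently, Garg, Oliveira and Sengupta [GOS22] obtained $O(\delta^{-54})$, also allowing linear forms. Both proofs refine Shpilka's classification [Sh] of the ways a quadric can lie in the radical of two others. They split the configuration by these cases, control the parts through several iterative constructions, and reduce to linear Sylvester–Gallai theorems.

In arbitrary degree, dimension bounds are known when *every* pair satisfies the condition. Oliveira and Sengupta [OS] proved this using Stillman uniformity. Garg, Oliveira and Sengupta [GOS25] extended it to the weaker "product" condition used below.

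### What is new

Given polynomials $F_1,\dots,F_m$, call $j\ne i$ a *partner* of $i$ if every common zero of $F_i$ and $F_j$ is a zero of some $F_k$ with $k\notin\{i,j\}$. The index $k$ may depend on the zero.

**Theorem 2.** *Let $\delta>0$, and let $F_1,\dots,F_m\in\mathbb C[x_1,\dots,x_n]$ be nonconstant, pairwise coprime polynomials of degree at most $d$. If every index has at least $\delta m$ partners, then*
$$\rho:=\operatorname{trdeg}_{\mathbb C}(F_1,\dots,F_m)\le \frac{34\,d^6}{\delta}
\qquad\text{and}\qquad
\dim\operatorname{span}(F_1,\dots,F_m)\le\binom{\rho+d}{d}.$$

Theorem 1, and hence the theorems of [PS] and [GOS22], follows by taking $d=2$. We work with general $d$ because it requires no extra step. To my knowledge, both the exponent in Theorem 1 and the robust statement for $d\ge3$ are new.

**The idea.** Cut the hypersurfaces $F_i=0$ with a generic plane, and translate the plane. The first-order motion of the $i$-th curve is recorded by a vector space $V_i$ of bounded dimension. The motion of a point lying on three curves is determined by any two of them, which gives a linear dependence among three of the $V_i$. If $\sum V_i$ has large dimension, a suitable linear map makes most pairs of these spaces far from parallel. That leaves room for only a few such dependences.

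**Credit for ideas.** The scaling in Section 2 is a variant of theorems of Barthe [Ba] and Forster [Fo]. Dvir and Hu [DH] used such scalings for Sylvester–Gallai arrangements of subspaces. We prove our variant by the fixed-point argument familiar from Perron–Frobenius theory. Counting triples through a point parallels the treatment of special lines in [BDWY]. First-order motions of configurations are bounded by scaling methods in [DGOS]. The variable reduction in Section 5 is as in [BMS].

### Textbook tools

Besides basic linear algebra and field theory, we use Brouwer's fixed point theorem, Bézout's bound for plane curves, and the following three facts. See [BMS] for the first and [Wa] for the others.

**Jacobian criterion.** The transcendence degree of a family of complex polynomials is the maximum, over all points, of the rank of its Jacobian matrix.

For the other two facts, let $f\in\mathbb C[s,t]$ have total degree $q\ge1$ and a nonzero coefficient of $s^q$.

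**Resultants.** For $h\in\mathbb C[s,t]$ put $R(f,h)=\prod_\sigma h(\sigma,t)$, where $\sigma$ runs with multiplicity over the $q$ roots of $f$ as a polynomial in $s$. Then $R(f,h)$ is a polynomial in $t$ over the field generated by the coefficients of $f$ and $h$. If $f$ and $h$ are coprime, it is nonzero and its roots are the $t$-coordinates of their common zeros. Its degree is at most $\deg f\cdot\deg h$, with equality if the top-degree homogeneous parts of $f$ and $h$ are coprime.

**Newton–Puiseux.** Suppose an algebraically closed field $L\subseteq\mathbb C$ contains $t_0$ and the coefficients of $f$. Then for some $e\ge1$, all $q$ roots in $s$ of $f(s,t_0+\tau^e)$ are power series in $L[[\tau]]$.

## 2. A lemma on subspaces

**Lemma 3.** *Let $V_1,\dots,V_m$ be subspaces of dimension at most $D$ in a complex vector space $E$ of dimension $r\ge1$. There are a nonzero linear map $T:E\to\mathbb C^r$ and a graph $G$ on $\{1,\dots,m\}$ such that, with $U_i=TV_i$:*

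*(a) every vertex has degree at most $4D^2m/r$, and $i$ is isolated if $U_i=0$;*

*(b) if a set $J$ of two or three vertices contains no edge, then the sum $\sum_{i\in J}U_i$ is direct.*

**Proof.** Identify $E$ with $\mathbb C^r$ and put $\lambda=Dm/r$. We first find $T\neq0$ such that the orthogonal projections $P_i$ onto $TV_i$ satisfy
$$\sum_i\|P_iu\|^2\le\lambda\|u\|^2\qquad\text{for all }u\in TE.\tag{1}$$

For a positive definite Hermitian matrix $H$, let $P_i^H$ be the orthogonal projection onto $H^{1/2}V_i$, and set
$$S(H)=H^{1/2}\sum_i\bigl(I-P_i^H\bigr)H^{1/2}.$$
Then $S$ is continuous and $0\preceq S(H)\preceq mH$. So for $\varepsilon>0$, the map
$$H\longmapsto \frac{S(H)+\varepsilon I}{\operatorname{tr}(S(H)+\varepsilon I)}$$
sends the nonempty compact convex set $\{H:\operatorname{tr}H=1,\ H\succeq\frac{\varepsilon}{m+\varepsilon r}I\}$ to itself. By Brouwer's theorem, some $H$ in this set satisfies $S(H)+\varepsilon I=\mu H$ for a real number $\mu$. Multiplying by $H^{-1}$ and taking traces gives
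$$\mu r\ge\sum_i(r-\dim V_i)\ge(m-\lambda)r.$$
Now $x^*S(H)x$ is the sum of the squared distances from $H^{1/2}x$ to the spaces $H^{1/2}V_i$. Hence, for all $x\in E$ and $v_i\in V_i$,
$$\sum_i\|H^{1/2}(x-v_i)\|^2+\varepsilon\|x\|^2\ \ge\ (m-\lambda)\|H^{1/2}x\|^2 .$$
Let $\varepsilon\to0$ along a sequence for which $H^{1/2}$ converges, say to $T$. Then $\operatorname{tr}T^2=1$, so $T\ne0$, and
$$\sum_i\|Tx-Tv_i\|^2\ge(m-\lambda)\|Tx\|^2 .$$
Choose $v_i$ with $Tv_i=P_iTx$. Pythagoras' theorem then gives (1).

Join distinct $i,j$ in $G$ if there are unit vectors $u\in U_i$ and $v\in U_j$ with $|\langle u,v\rangle|\ge\frac12$.

(a) Let $B$ be an orthonormal basis of $U_i$. For each neighbour $j$ of $i$, with $u,v$ as above,
$$\sum_{w\in B}\|P_jw\|^2\ge\sum_{w\in B}|\langle w,v\rangle|^2=\|P_iv\|^2\ge\tfrac14 .$$
By (1), the left side summed over all $j$ is at most $\lambda\dim U_i$. So $i$ has at most $4\lambda\dim U_i$ neighbours.

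(b) Suppose $\sum_{i\in J}u_i=0$, with $u_i\in U_i$ not all zero. Let $u_i$ be a longest of these vectors. Then $\|u_i\|^2\le\sum_{j\in J\setminus\{i\}}|\langle u_i,u_j\rangle|$, and this sum has at most two terms. So some $j\neq i$ has $u_j\ne0$ and
$$|\langle u_i,u_j\rangle|\ge\tfrac12\|u_i\|^2\ge\tfrac12\|u_i\|\|u_j\|.$$
Thus $ij$ is an edge. ∎

## 3. Moving a plane section

In Sections 3 and 4, the $F_i$ are as in Theorem 2 and are also **homogeneous**, of degrees $d_i$.

Let $K_0$ be the countable field generated by their coefficients. Choose $a,b,c\in\mathbb C^n$ whose $3n$ coordinates are algebraically independent over $K_0$. Put
$$f_i(s,t)=F_i(c+sa+tb),\qquad C_i=\{f_i=0\}\subset\mathbb C^2 .$$
The top-degree part of $f_i$ is $F_i(sa+tb)$, and its coefficient of $s^{d_i}$ is $F_i(a)\ne0$.

These top-degree parts are pairwise coprime. Indeed, for $i\ne j$ the projective set $F_i=F_j=0$ has codimension two, so some projective line misses it. The resultant of the binary forms $F_i(sa+tb)$ and $F_j(sa+tb)$ is therefore a nonzero polynomial over $K_0$ evaluated at $(a,b)$, and so is nonzero. Consequently the $f_i$ are pairwise coprime, and
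$$\deg R(f_j,f_i)=d_id_j,\qquad |C_i\cap C_j|\le d^2\qquad(i\neq j).\tag{2}$$

Translating the plane corresponds to differentiating with respect to $c$. Let $K\subset\mathbb C$ be the algebraic closure of $K_0(a,b,c)$. In characteristic zero, derivations extend uniquely to algebraic extensions. So the partial derivatives $\partial/\partial c_\nu$ of the rational function field $K_0(a,b,c)$ extend to $K$. Write
$$\nabla z=(\partial z/\partial c_1,\dots,\partial z/\partial c_n)\in\mathbb C^n\qquad(z\in K),$$
and define
$$V_i=\operatorname{span}_{\mathbb C}\{\nabla z: z\text{ is a coefficient of }f_i\}.$$
For example, if $F_i=x^{\mathsf T}M_ix$ with $M_i$ symmetric, then $V_i=\operatorname{span}(M_ia,M_ib,M_ic)$.

The top-degree coefficients of $f_i$ do not involve $c$, so $\dim V_i\le\binom{d+1}2\le d^2$. The constant coefficient is $F_i(c)$, so $V_i$ contains the gradient of $F_i$ at $c$. No nonzero minor of the Jacobian vanishes at $c$, so the Jacobian criterion gives
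$$1\le\rho\le r:=\dim(V_1+\dots+V_m)\le d^2m.\tag{3}$$

Write $t_p$ for the $t$-coordinate of a point $p\in\mathbb C^2$. The next lemma shows that two curves determine the motion of their intersection points.

**Lemma 4.** *For every subspace $W\subseteq\mathbb C^n$, the set $K_W=\{z\in K:\nabla z\in W\}$ is an algebraically closed field. If $i\ne j$ and $p\in C_i\cap C_j$, then $t_p\in K$ and $\nabla t_p\in V_i+V_j$.*

**Proof.** The sum, product and quotient rules show that $K_W$ is a field. Let $z\in K$ be algebraic over it, with minimal polynomial $\pi=\sum_\nu\pi_\nu X^\nu$. Differentiating $\pi(z)=0$ gives
$$\pi'(z)\nabla z=-\sum_\nu z^\nu\nabla\pi_\nu\in W.$$
Since $\pi'(z)\ne0$, we get $z\in K_W$. For the last claim take $W=V_i+V_j$, and note that $t_p$ is a root of the nonzero polynomial $R(f_j,f_i)\in K_W[t]$. ∎

Conversely, if one curve is held still and the other moves, then under a coprimality condition some intersection point moves.

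**Lemma 5.** *Let $i\ne j$, and let $\varphi$ be a linear functional on $\mathbb C^n$ that vanishes on $V_j$. Let $g\in\mathbb C[s,t]$ be obtained by applying $\varphi\circ\nabla$ to each coefficient of $f_i$. If $g$ is coprime to $f_j$, then $\varphi(\nabla t_p)\ne0$ for some $p\in C_i\cap C_j$.*

For two conics the reason is that otherwise $g$, which has degree at most one, would have four zeros on $C_j$, counted with multiplicity.

**Proof.** Suppose not. Then the algebraically closed field $L=K_{\ker\varphi}$ contains the coefficients of $f_j$ and every root of $R(f_j,f_i)$. Fix such a root $t_0$. By Newton–Puiseux, for some $e$ the roots $\sigma$ of $f_j(s,t_0+\tau^e)$ lie in $L[[\tau]]$.

By the product rule, $\varphi\circ\nabla$ is $L$-linear. Applying it coefficientwise to the power series $f_i(\sigma,t_0+\tau^e)$ therefore yields $g(\sigma,t_0+\tau^e)$. Zero coefficients stay zero, so
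$$\operatorname{ord}_\tau g(\sigma,t_0+\tau^e)\ \ge\ \operatorname{ord}_\tau f_i(\sigma,t_0+\tau^e).$$
Summing over $\sigma$ shows that $R(f_j,g)$ vanishes at $t_0$ to at least the same order as $R(f_j,f_i)$. This holds for every root $t_0$, so $R(f_j,f_i)$ divides $R(f_j,g)$.

But $\deg g<d_i$, because $\nabla$ kills the top-degree coefficients of $f_i$. So $R(f_j,g)$ is a nonzero polynomial of degree less than $d_id_j$. This contradicts (2). ∎

## 4. The count

**Proposition 6.** *For homogeneous $F_i$, we have $\rho\le r\le17d^6/\delta$.*

**Proof.** Apply Lemma 3 with $E=V_1+\dots+V_m$ and $D=d^2$. We obtain a map $T$, spaces $U_i=TV_i$, and a graph $G$ of maximum degree at most $\Delta=4d^4m/r$. Extend $T$ linearly to $\mathbb C^n$. The set $A=\{i:U_i\ne0\}$ is nonempty, because $T$ is nonzero on $E$.

Call a point $p\in\mathbb C^2$ *special* if it lies on at least three of the curves and $T\nabla t_p\ne0$. Let $N$ be the number of triples $(i,j,p)$ with $i\neq j$ and $p\in C_i\cap C_j$ special.

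*Upper bound.* Let $p$ be special and lie on exactly $q\ge3$ curves. If $C_i,C_j,C_k$ are three of them, Lemma 4 gives
$$0\ne T\nabla t_p\in(U_i+U_j)\cap(U_i+U_k)\cap(U_j+U_k).$$
So the sum $U_i+U_j+U_k$ is not direct, and $\{i,j,k\}$ contains an edge by Lemma 3(b). Each pair lies in $q-2$ such triples. Hence at least $\binom q3/(q-2)=\frac13\binom q2$ of the pairs of curves through $p$ are edges.

By Lemma 3(a), there are at most $|A|\Delta$ ordered pairs of adjacent vertices. By (2), each such pair of curves shares at most $d^2$ points. Therefore
$$N\le3d^2|A|\Delta.$$

*Lower bound.* Fix $i\in A$ and a nonzero linear functional $\psi$ on $U_i$. Let $g$ be obtained by applying $\psi\circ T\circ\nabla$ to each coefficient of $f_i$. Then $g\ne0$ by the definition of $V_i$, and $\deg g<d$. Since the $f_j$ are pairwise coprime, fewer than $d$ of them share a factor with $g$. So $i$ has at least $\delta m-\Delta-d$ partners $j$ such that $ij$ is not an edge and $f_j$ is coprime to $g$.

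For each such $j$, Lemma 3(b) gives $U_i\cap U_j=0$. We can therefore extend $\psi$ to a functional on $\mathbb C^r$ that vanishes on $U_j$, and this does not change $g$. Lemma 5 with $\varphi=\psi\circ T$ gives a point $p\in C_i\cap C_j$ with $T\nabla t_p\neq0$. Since $j$ is a partner of $i$, this point lies on a third curve, so it is special. Therefore
$$N\ge|A|(\delta m-\Delta-d).$$

Comparing the two bounds, and using $r\le d^2m$ from (3), we get
$$\delta m\le(3d^2+1)\Delta+d\le(12d^6+4d^4+d^3)\,\frac mr\le 17d^6\,\frac mr .\qquad∎$$

## 5. Proof of Theorem 2

**Removing homogeneity.** Since $\rho\le m$ and $\delta\le 1$, we may assume $m\ge3$. Homogenize each $F_i$ with a new variable $x_0$. Add the $m$ linear forms $x_0+\nu y$ for $0\le\nu<m$, where $y$ is another new variable. The resulting $2m$ forms are pairwise coprime.

Old partners remain partners, because a common zero with $x_0=0$ is a zero of the added form $x_0$. Each added form has the other $m-1\ge\delta m$ added forms as partners. Proposition 6, with $\delta/2$ in place of $\delta$, bounds the transcendence degree of the new family by $34d^6/\delta$. Setting $x_0=1$ preserves algebraic relations, so $\rho\le34d^6/\delta$.

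**From transcendence degree to dimension.** Choose a point at which some $\rho\times\rho$ minor of the Jacobian of $F_1,\dots,F_m$ is nonzero. Keep the $\rho$ variables that index this minor, and fix the others at their values at that point.

This substitution maps $\mathbb C[F_1,\dots,F_m]$ onto a domain that still has transcendence degree $\rho$, by the Jacobian criterion. Passing to the quotient of a finitely generated domain over $\mathbb C$ by a nonzero prime ideal lowers its transcendence degree. So the substitution is injective on $\mathbb C[F_1,\dots,F_m]$. It therefore embeds $\operatorname{span}(F_1,\dots,F_m)$ in the space of polynomials of degree at most $d$ in $\rho$ variables, which has dimension $\binom{\rho+d}{d}$.

This proves Theorem 2, and with it Theorem 1. ∎

**Remark.** For fixed $d$, the bound $\rho=O(1/\delta)$ is optimal. Take $q$ triples $\{P,Q,P+Q\}$ of general forms of degree $d$, with different triples in disjoint sets of variables. Then $\delta=2/(3q)$ and $\rho=2q$. Peleg and Shpilka conjecture that for quadratics the linear span also has dimension $O(1/\delta)$. We do not prove that here.
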